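\documentclass[a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\add}{\mathsf{add}\,}
\newcommand{\modd}{\mathsf{mod}\,}
\newcommand{\smod}{\underline{\mathsf{mod}}\,}
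\newcommand{\C}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\SP}{\mathbb S}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Exotic triangulations of cluster categories]{Exotic triangulations of cluster categories and recognition from hearts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The heart of a cluster tilting object carries much of the structure of the ambient triangulated category. By a theorem of Keller and Reiten, an algebraic $2$-Calabi-Yau category is even determined by this heart when the latter is the module category of an acyclic quiver. We show that their theorem is false without the word ``algebraic''. Over an algebraically closed field $k$ of characteristic two, the cluster category of type $A_6$, with its usual shift functor, has $2^{|k|}$ inequivalent triangulations, in the sense of Verdier, which admit neither an algebraic nor a topological model. They all have the same cotorsion pairs, hearts and Auslander-Reiten triangles as the usual one. The same holds for infinitely many types $A_n$. In particular, a Hom-finite triangulated category over an algebraically closed field with finitely many indecomposable objects need not have a model. The main tool is a way of twisting a triangulation by an additive trace which preserves the octahedral axiom.
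\end{abstract}
\maketitle

\section{Introduction}

If $T$ is a cluster tilting object of a Krull-Schmidt, Hom-finite triangulated category $\C$, then $\C/\add T$ is equivalent to the category of modules over $\End_\C(T)$. This is due to Buan, Marsh and Reiten \cite{BMR} for cluster categories, to Keller and Reiten \cite{KR1} for $2$-Calabi-Yau categories, and to Koenig and Zhu \cite{KZ} in general. The quotient is the heart of the cotorsion pair $(\add T,\add T)$, and hearts exist for all cotorsion pairs and twin cotorsion pairs \cite{N1,N2,LN}. Liu, Yang and Zhou \cite{LYZ} proved that these hearts are quasi-abelian and that their almost split sequences lift to the ambient category. They deduced that a cluster tilting object forces $\C$ to have a Serre functor. Nothing beyond Verdier's axioms is needed for any of this.

One would like to go further and recover $\C$ itself from a heart. The basic result of this kind is the recognition theorem of Keller and Reiten \cite{KR2}. It says that, over an algebraically closed field, an \emph{algebraic} Hom-finite $2$-Calabi-Yau category with a cluster tilting object whose quiver $Q$ is acyclic is triangle equivalent to the cluster category of $Q$. An enhancement is also assumed in the structure theorem of Keller and Liu \cite{KL}, in the classification of finite triangulated categories up to triangle equivalence by Amiot \cite{Am} and Muro \cite{Mu}, and in its extension by Jasso and Muro \cite{JM}. The subject of this article is whether that assumption can be removed.

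\begin{defn}
A triangulated category is \emph{finite} if it is Krull-Schmidt and Hom-finite and has finitely many indecomposable objects up to isomorphism. A triangulated category \emph{has a model} if it admits a fully faithful triangle functor, not necessarily linear, to the homotopy category of a stable $\infty$-category.
\end{defn}

Algebraic triangulated categories, over any ground ring, have a model, and so do topological ones. Muro, Schwede and Strickland \cite{MSS} found the first triangulated categories without a model. Their basic example, the category of finitely generated free $\ZZ/4$-modules, is not linear over a field. Rizzardo and Van den Bergh \cite{RV} constructed a category which is linear over a field and has no enhancement, but it is not finite. Very recently D\'iaz Cabrera and Muro \cite{DM} constructed an exotic finite \emph{pre}triangulated category over any algebraically closed field. The octahedral axiom is not part of that notion. As far as we know, no finite triangulated category over a field has been shown to lack a model. Our main result provides such categories, and finds them among the most familiar examples of cluster theory.

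\begin{thm}\label{A}{\rm (see Theorem \ref{nomodel} and Theorem \ref{many} for details)}
Let $k$ be an algebraically closed field of characteristic $2$. Let $n\geq 6$ be such that $5$ is congruent to a power of $2$ modulo $3(n+3)$; for instance $n=6$, $n=10$, or $n=3^i-3$ with $i\geq 2$. Then the cluster category of type $A_n$ over $k$, with its usual shift functor, carries a triangulation which satisfies all of Verdier's axioms and has no model. There are $2^{|k|}$ such triangulations, no two of which are $k$-linearly triangle equivalent.
\end{thm}

The new triangulations differ from the usual one only in the connecting morphisms of certain triangles. Hearts cannot see this difference, and we obtain the following answer to the question above.

\begin{thm}\label{B}{\rm (see Proposition \ref{same} and Theorem \ref{KRfails} for details)}
The recognition theorem of Keller and Reiten is false for general triangulated categories. For $k$ and $n$ as above, there is a finite $2$-Calabi-Yau triangulated category which has a cluster tilting object with endomorphism algebra $kA_n$ and is not triangle equivalent to any cluster category. It has the same twin cotorsion pairs, hearts and Auslander-Reiten triangles as the cluster category of type $A_n$.
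\end{thm}

We explain the method. A finite triangulated category $\C$ is the category of projective modules over a self-injective algebra $\La$. Heller \cite{He} showed that one can alter its triangles by natural automorphisms of the identity functor of $\smod\La$ without losing the first three axioms; see also \cite{Am,DM}. The difficulty is the octahedral axiom. By Serre duality in $\smod\La$, a natural endomorphism of the identity is the same thing as a trace. We show that a simple condition on this trace is enough, in any characteristic.

\begin{thm}{\rm (see Definition \ref{addtr} and Theorem \ref{twist} for details)}
Let $\C$ be a finite triangulated category over an algebraically closed field. Every trace on $\smod\La$ which is additive on short exact sequences and vanishes on simple modules defines a triangulation of $\C$. Different traces define different triangulations.
\end{thm}

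Hochschild cohomology classes give additive traces, but for cluster categories of type $A$ these produce nothing new. However, additivity is preserved when the values of a character are changed by an additive map $k\to k$ which is not linear. We start with a character defined by the Euler derivation of $\La$ and apply a power of the Frobenius map to it. The congruence in Theorem \ref{A} is what turns the result into a linear trace again. To exclude a model we use universal Toda brackets, an idea for which we refer to \cite{BKS,Sa,Mu}. Characteristic $2$ is essential for our construction, and we do not decide whether examples exist in other characteristics.

The article is arranged as follows. Section 2 fixes notation and describes the cluster categories. Section 3 proves the twisting theorem. In Section 4 we construct additive traces, and in Section 5 we show that the resulting triangulations have no model. Section 6 contains the applications.

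\section{Preliminaries}

Let $k$ be an algebraically closed field and $D=\Hom_k(-,k)$. Modules are finite dimensional right modules.

Let $\C$ be a finite $k$-linear triangulated category with shift functor $[1]$ and class of triangles $\Delta$. We write $(f,g,h)$ for a sequence $X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}X[1]$. Let $G$ be a basic additive generator and $\La=\End_\C(G)$. We identify $\C$ with the category of projective $\La$-modules by means of $\Hom_\C(G,-)$, so kernels and images are taken in $\modd\La$. The algebra $\La$ is self-injective, triangles give long exact sequences of modules, and every module is the image of a morphism of $\C$ \cite{He}.

A morphism of modules is \emph{stably zero} if it factors through a projective module. We use the same letter for a morphism and for its class in the stable category $\smod\La$. Since projective modules are injective, we have the following fact.

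\begin{lem}\label{ext}
A stably zero morphism extends along any monomorphism, and lifts along any epimorphism, to a stably zero morphism.
\end{lem}

We need an explicit form of Serre duality in $\smod\La$. Let $K$ be the kernel of the multiplication map $\La\otimes_kD\La\to D\La$, and put $S=-\otimes_\La K$. The bimodule $K$ is projective on each side. Hence $S$ is exact and preserves projective modules, and there is a natural exact sequence
$$0\to SM\to M\otimes_kD\La\to \nu M\to 0,$$
where $\nu$ is the Nakayama functor. So $S$ induces the autoequivalence $\Omega\nu$ of $\smod\La$. For $\phi\colon N\to SM$, let $\bar\phi\colon N\to M$ be the $k$-linear map obtained by composing $\phi$ with evaluation at $1\in\La$. For $\phi\colon M\to SM$, let $\tr_M(\phi)$ be the ordinary trace of $\bar\phi$.

\begin{lem}\label{serre}
\begin{itemize}
\item[(1)] We have $\tr_M(\phi f)=\tr_N(Sf\circ\phi)$ for all $f\colon M\to N$ and $\phi\colon N\to SM$.
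\item[(2)] The rule $(f,\phi)\mapsto\tr_M(\phi f)$ induces a perfect pairing $\sHom(M,N)\times\sHom(N,SM)\to k$.
\item[(3)] If $\xi\colon 0\to L\to M\to N\to 0$ is exact and $(\phi_L,\phi_M,\phi_N)\colon\xi\to S\xi$ is a morphism of short exact sequences, then $\tr_M(\phi_M)=\tr_L(\phi_L)+\tr_N(\phi_N)$.
\end{itemize}
\end{lem}

\begin{proof}
Parts (1) and (3) follow from the corresponding properties of the ordinary trace.

For (2), the map $\phi\mapsto\bar\phi$ identifies $\Hom_\La(N,M\otimes_kD\La)$ with $\Hom_k(N,M)=D\Hom_k(M,N)$. Let $y\in N$ and $u\in\Hom_\La(M,\La)$. The value at $u$ of the image of $\phi(y)$ in $\nu M=D\Hom_\La(M,\La)$ equals the trace of the composite of $\bar\phi$ with $y\,u(-)\colon M\to N$. The maps $y\,u(-)$ span the stably zero morphisms. Thus $\Hom_\La(N,SM)$ is the annihilator of the stably zero morphisms $M\to N$, and it maps onto $D\sHom(M,N)$. A morphism $N\to Q\to SM$ with $Q$ projective pairs to zero with every $f$, because $M\to N\to Q$ is stably zero. We get a surjection $\sHom(N,SM)\to D\sHom(M,N)$. The two spaces have the same dimension by the Auslander-Reiten formula.
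\end{proof}

We now describe the cluster category of type $A_n$ over a field of characteristic $2$, and put $m=n+3$. It is the orbit category $D^b(kA_n)/\tau^{-1}[1]$ of \cite{BMRRT}, which is an algebraic $2$-Calabi-Yau triangulated category by \cite{K}. The following description comes from that of $D^b(kA_n)$ as a mesh category \cite{Ha}; see also \cite{CCS}.

The indecomposable objects are the pairs of integers $(i,j)$ with $2\leq j-i\leq m-2$, subject to the identification $(i,j)=(j,i+m)$. We have $(i,j)[1]=(i-1,j-1)$. The morphisms are generated by the arrows $(i,j)\to(i+1,j)$ and $(i,j)\to(i,j+1)$. All squares commute, and a path through a pair outside the strip is zero. A path from $(i,j)$ to $(i',j')$ is non-zero if and only if
\begin{equation}\label{rect}
i\leq i'\leq j-2\quad\text{and}\quad j\leq j'\leq i+m-2 .
\end{equation}
Each indecomposable object has at most one representative in this rectangle. So the morphism spaces between indecomposable objects have dimension at most one, and the centre of $\La$ is $k$.

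The non-zero paths, taken up to commutativity, form together with the zero morphisms a pointed category $\Pi$. For a commutative ring $R$, let $R[\Pi]$ be the $R$-algebra which has these non-zero paths as a basis. Then $\La=k[\Pi]$. We grade $\La$ by path length. By \eqref{rect}, the socle of each indecomposable projective module lies in degree $m-4$.

Finally, we recall the case $d=1$ of \cite[Theorem A]{JM}, which goes back to \cite{Mu}. For an algebraic finite triangulated category over a perfect field, there is a stable isomorphism of bimodules
\begin{equation}\label{period}
\Omega^3_{\La^e}\La\cong I,\qquad\text{where } I=\Hom_\C(G[1],G).
\end{equation}
The bimodule $I$ is invertible, and $-\otimes_\La I$ induces $[-1]$ on $\C$.

\section{The twisted categories are triangulated}

In this section $\C$ is any finite triangulated category over $k$.

\begin{defn}\label{addtr}
An \emph{additive trace} is a family $t$ of linear forms $t_M\colon\sHom(M,SM)\to k$ with the following properties.
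\begin{itemize}
\item[(T1)] $t_M(\phi f)=t_N(Sf\circ\phi)$ for all $f\colon M\to N$ and $\phi\colon N\to SM$.
\item[(T2)] $t_M(\phi_M)=t_L(\phi_L)+t_N(\phi_N)$ for every exact sequence $\xi\colon0\to L\to M\to N\to0$ and every morphism $(\phi_L,\phi_M,\phi_N)\colon\xi\to S\xi$.
\end{itemize}
\end{defn}

Fix an additive trace $t$ such that $t_M=0$ for all simple modules $M$. By Lemma \ref{serre} there is a unique $\eps_M\in\sEnd(M)$ with
$$\tr_M(\phi\,\eps_M)=t_M(\phi)\quad\text{for all }\phi\colon M\to SM.$$

\begin{prop}\label{lift}
\begin{itemize}
\item[(1)] The $\eps_M$ form a natural endomorphism of the identity functor of $\smod\La$, and each $\eps_M$ is nilpotent.
\item[(2)] Every exact sequence $\xi\colon0\to L\xrightarrow{f}M\xrightarrow{g}N\to0$ has an endomorphism whose components represent $\eps_L$, $\eps_M$ and $\eps_N$.
\end{itemize}
\end{prop}

\begin{proof}
(1) For $u\colon M\to N$ and $\phi\colon N\to SM$ we have
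$$\tr_M(\phi u\eps_M)=t_M(\phi u)=t_N(Su\circ\phi)=\tr_N(Su\circ\phi\,\eps_N)=\tr_M(\phi\,\eps_Nu).$$
Hence $u\eps_M=\eps_Nu$. If $\eps_N^i=0$ and $\eps_L^j=0$ in an exact sequence as in (2), then $\eps_M^i$ factors through $f$, so $\eps_M^{i+j}=0$. Since $\eps$ vanishes on simple modules, nilpotency follows by induction on the length.

(2) By naturality and Lemma \ref{ext}, $\xi$ has an endomorphism $e=(e_L,e_M,e_N)$ such that $e_L$ and $e_M$ represent $\eps_L$ and $\eps_M$. Put $\gamma=\eps_N-e_N$. For any $\phi\colon\xi\to S\xi$, we apply (T2) to $\phi$ and Lemma \ref{serre}(3) to $\phi e$. This gives
\begin{equation}\label{orth}
\tr_N(\phi_N\gamma)=0 .
\end{equation}
Choose a monomorphism $L\to Q$ with $Q$ injective and with cokernel $L'$. Extend it to $M\to Q$, and let $h\colon N\to L'$ be the induced morphism. Under Serre duality, the map
$$\sHom(L',M)\to\sEnd(N),\qquad v\mapsto gvh,$$
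has transpose $\beta\mapsto Sh\circ\beta g$, where $\beta\in\sHom(N,SN)$. If $Sh\circ\beta g$ is stably zero, then $\beta g$ factors stably through $Sg$. By Lemma \ref{ext} it factors through $Sg$ in $\modd\La$, so $\beta=\phi_N$ for some $\phi\colon\xi\to S\xi$. Thus \eqref{orth} says that $\gamma$ is orthogonal to the kernel of the transpose, and therefore $\gamma=gvh$ for some $v$.

Now $(0,vhg,gvh)$ is an endomorphism of $\xi$. Its middle component is stably zero, since $hg$ factors through $Q$. Adding it to $e$ gives the required endomorphism.
\end{proof}

\begin{defn}
An automorphism of a module $M$ is \emph{admissible} if its stable class is $1+\eps_M$. Let $h=ip$ be the factorization of a morphism through its image. For an admissible automorphism $\alpha$ of $\im h$, put $h^\alpha=i\alpha p$. Let $\Delta_t$ be the class of all sequences $(f,g,h^\alpha)$ with $(f,g,h)\in\Delta$ and $\alpha$ admissible.
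\end{defn}

\begin{lem}\label{adm}
\begin{itemize}
\item[(1)] Let $0\to A\to B\to Q\to0$ and $0\to Q\to C\to W\to0$ be exact. There are admissible automorphisms of $A,B,Q,C,W$ which commute with all four morphisms. In particular, every module has an admissible automorphism.
\item[(2)] Let $0\to L\to P\to N\to0$ be exact with $P$ projective. Every admissible automorphism of one end term extends to an automorphism of the sequence which is admissible on the other end term.
\end{itemize}
\end{lem}

\begin{proof}
(1) Proposition \ref{lift} gives endomorphisms $(e_A,e_B,e_Q)$ and $(e'_Q,e_C,e_W)$ of the two sequences which represent $\eps$. By Lemma \ref{ext}, $e_Q-e'_Q$ extends to a stably zero morphism $C\to Q$. After adding its composite with $Q\to C$ to $e_C$, we may assume that $e_Q'=e_Q$. We get an endomorphism $e$ of the whole diagram, and all components of some power of $e$ are stably zero. Let $\pi$ be the Fitting idempotent which projects onto the part where $e$ is invertible. It is a multiple of every power of $e$, so its components are stably zero. Hence $e(1-\pi)$ is nilpotent and still represents $\eps$. We take $1+e(1-\pi)$.

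(2) Write $P=P'\oplus P''$, where $P'$ is an injective hull of $L$. An admissible automorphism of $L$ extends to an automorphism of $P'$, and we take the identity on $P''$. The stable class of the induced automorphism of $N$ depends only on the stable class on $L$. By Proposition \ref{lift}(2), it is $1+\eps_N$. The other case is dual.
\end{proof}

\begin{thm}\label{twist}
The class $\Delta_t$ is a triangulation of $(\C,[1])$. Moreover, $\Delta_t$ determines $t$.
\end{thm}

\begin{proof}
{\bf (TR1)} By the naturality of $\eps$, the class $\Delta_t$ is closed under isomorphisms. It contains the sequences $(1_X,0,0)$. By Lemma \ref{adm}(1), every morphism begins a sequence in $\Delta_t$.

{\bf (TR2)} Let $(f,g,h)\in\Delta$ have third object $Z$. An automorphism $(\beta,\gamma,\alpha)$ of the exact sequence $0\to\im g\to Z\to\im h\to0$, with $\alpha$ and $\beta$ admissible, gives an isomorphism
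$$(1,1,\gamma)\colon(f,g,h^\alpha)\to(f,g^\beta,h).$$
By Lemma \ref{adm}(2), either $\alpha$ or $\beta$ can be prescribed. So we may equally well twist the second morphism of a triangle. The rotation $(g,h^\alpha,-f[1])$ of $(f,g,h^\alpha)$ is such a twist, hence lies in $\Delta_t$. The inverse rotation is isomorphic to $(-h[-1],f,g^\beta)$, which also lies in $\Delta_t$.

{\bf (TR3)} Let $(f,g,h)$ and $(f',g',h')$ be in $\Delta$, with image factorizations $h=ip$ and $h'=i'p'$. Let $\alpha,\alpha'$ be admissible, and suppose that $f'u=vf$. There is $w$ with $wg=g'v$ and $h'w=u[1]h$. It induces $s\colon\im h\to\im h'$ with $sp=p'w$ and $i's=u[1]i$. By naturality, $\alpha's-s\alpha$ is stably zero, so it equals $\alpha'p'\psi$ for some $\psi$. Put $w'=w-\psi p$. Then $w'g=g'v$, and
$$h'^{\alpha'}w'=i'\alpha'sp-i'(\alpha's-s\alpha)p=i's\alpha p=u[1]h^\alpha .$$

{\bf (TR4)} By the first three axioms, any two sequences in $\Delta_t$ which begin with the same morphism are isomorphic. So, given $f\colon X\to Y$ and $g\colon Y\to Z$, it is enough to construct one octahedron on $f$ and $g$. Take an octahedron for $\Delta$. It consists of triangles
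$$(f,f',f''),\qquad(gf,h',h''),\qquad(g,g',g''),\qquad(u,v,w)$$
such that $uf'=h'g$, $vh'=g'$ and
\begin{equation}\label{oct}
h''u=f'',\qquad g''v=f[1]h'',\qquad w=f'[1]g''.
\end{equation}
Put $A=\im f''$, $B=\im h''$, $Q=\im(g''v)$, $C=\im g''$ and $W=\im w$. Then $A\subseteq B\subseteq X[1]$ and $Q\subseteq C\subseteq Y[1]$. Since $\Ker f[1]=A$ and $\Ker w=\im v$, we have exact sequences
$$0\to A\to B\xrightarrow{f[1]}Q\to0,\qquad0\to Q\to C\xrightarrow{f'[1]}W\to0 .$$
Choose admissible automorphisms as in Lemma \ref{adm}(1), and twist $f''$, $h''$, $g''$ and $w$ by those of $A$, $B$, $C$ and $W$. The four new sequences lie in $\Delta_t$. The three equations \eqref{oct} still hold, because the automorphisms commute with the morphisms of the two exact sequences. The other two equations involve no twisted morphism. This is the required octahedron.

For the last assertion, suppose that $\Delta_t=\Delta_{t'}$. Given a module $M$, choose $(f,g,h)\in\Delta$ with $\im h=M$, and write $h=ip$. Let $\alpha$ and $\alpha'$ be admissible for $t$ and $t'$ respectively. By (TR3) there is $\gamma$ with $\gamma g=g$ and $h^{\alpha'}\gamma=h^\alpha$. Then $\gamma=1+\psi p$ for some $\psi$, and $\alpha=\alpha'(1+p\psi)$. As $p\psi$ is stably zero, $t$ and $t'$ give the same $\eps_M$. Hence $t=t'$.
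\end{proof}

\section{Additive traces for cluster categories}

From now on $k$ and $n$ are as in Theorem \ref{A}, and $\C$ is the cluster category of type $A_n$. We put
$$m=n+3,\qquad r=3m .$$
The hypothesis on $n$ implies that $r$ is prime to $10$, and that there is a power $q$ of $2$ with $4q\equiv5\pmod r$. Choose positive integers $a,b$ with $5a=4+rb$. Then
\begin{equation}\label{aq}
aq\equiv1\pmod r .
\end{equation}
For $n=6$ one can take $m=9$, $r=27$, $a=17$ and $q=8$.

Let $E$ be the Euler derivation of $\La$, which multiplies a path by its length. Its class in $\HH^1(\La)$ is a stable morphism of bimodules $\Omega_{\La^e}\La\to\La$ of degree $0$. It induces natural morphisms $E_M\colon\Omega M\to M$ in $\smod\La$. We write $K^i$ for the $i$-th tensor power of $K$ over $\La$.

\begin{lem}\label{bimod}
There are homogeneous bimodule morphisms $\iota\colon K^r\to\La$ and $\zeta\colon K^a\to K$ with the following properties.
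\begin{itemize}
\item[(1)] $\iota$ is a stable isomorphism, and $\iota\otimes1_K$ is stably equal to $1_K\otimes\iota$.
\item[(2)] For each module $M$, the morphism $\zeta_M\colon S^aM\to SM$ is stably the composite of an isomorphism $S^aM\to\Omega SM$ with $E_{SM}$.
\item[(3)] $r\deg\zeta\neq a\deg\iota$.
\end{itemize}
\end{lem}

\begin{proof}
We construct the morphisms over $\FF_2$ and then extend scalars. So in this proof $\La=\FF_2[\Pi]$. An automorphism of $\La$ which fixes the vertex idempotents $e_v$ is the identity, because each $e_u\La e_v$ has at most two elements. Hence an invertible bimodule is determined by the way it permutes the vertices. In particular, $I^m\cong\La$ and $D\La\cong I^{-2}$.

Write $\langle j\rangle$ for the shift which raises degrees by $j$, and $\Omega^i$ for $\Omega^i_{\La^e}\La$. Put $\ell=m-2$. The Auslander-Reiten triangles show that the third syzygy of a simple module in degree $0$ is the socle of a projective module generated in degree $2$. So it lies in degree $\ell$. Thus \eqref{period} gives $\Omega^3\cong I\langle\ell\rangle$, where $I$ is graded so as to be generated in degree $0$. The bimodule $D\La$ is generated in degree $2-\ell$. In the stable category of graded bimodules we obtain
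$$\Omega^r\cong\La\langle m\ell\rangle,\qquad D\La\cong\Omega^{-6}\langle m\rangle,\qquad K\cong\Omega^{-5}\langle m\rangle,$$
and hence
$$K^r\cong\La\langle m(r-5\ell)\rangle,\qquad K^a\cong(K\otimes_\La\Omega^1)\langle m(a-1-b\ell)\rangle .$$
Let $\iota$ represent the first isomorphism. Let $\zeta$ represent the composite of the second with $1_K\otimes E$. Then (2) holds, and
$$r\deg\zeta-a\deg\iota=rm(b\ell-a+1)-am(5\ell-r)=m(r-4\ell)=m(8-m)\neq0 .$$
Finally, $K$ is stably invertible, so its stable endomorphism ring is that of the bimodule $\La$, which is $\FF_2$. The two stable isomorphisms $K^{r+1}\to K$ in (1) therefore coincide.
\end{proof}

For $\phi\colon M\to SM$ in $\smod\La$, let $\phi^{(i)}=S^{i-1}\phi\circ\cdots\circ S\phi\circ\phi\colon M\to S^iM$, and let $\phi^{(0)}=1$. We define the \emph{norm} and the \emph{character} of $\phi$ by
$$\Nm(\phi)=\iota_M\phi^{(r)}\in\sEnd(M),\qquad\chi(\phi)=\tr_M(\zeta_M\phi^{(a)})\in k .$$
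We call $\phi$ \emph{normalized} if $\Nm(\phi)=1$. A normalized morphism is invertible. For $c\in k$ we have $\Nm(c\phi)=c^r\Nm(\phi)$ and $\chi(c\phi)=c^a\chi(\phi)$. By Lemma \ref{serre}, the character is invariant under the conjugations $\phi\mapsto Sg\circ\phi g^{-1}$, and it is additive on morphisms $\xi\to S\xi$ in the sense of (T2).

\begin{lem}\label{norm}
\begin{itemize}
\item[(1)] If $u$ is a polynomial in $\Nm(\phi)$, then $Su\circ\phi=\phi u$ and $\Nm(\phi u)=\Nm(\phi)u^r$.
\item[(2)] If $\Nm(\phi)$ is unipotent, then $\phi u$ is normalized for some power $u$ of $\Nm(\phi)$.
\item[(3)] If $\phi,\phi'\colon M\to SM$ are normalized and congruent modulo the radical of $\smod\La$, then $\chi(\phi)=\chi(\phi')$.
\end{itemize}
\end{lem}

\begin{proof}
(1) We have $S\Nm(\phi)\circ\phi=S\iota_M\circ\phi^{(r+1)}$ and $\phi\Nm(\phi)=\iota_{SM}\phi^{(r+1)}$. These agree by Lemma \ref{bimod}(1), and the assertions follow.

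(2) The order of a unipotent element is a power of $2$, and $r$ is odd. So some power $u$ of $\Nm(\phi)$ satisfies $u^r=\Nm(\phi)^{-1}$.

(3) Put $g=\sum_{i=0}^{r-1}(\phi'^{(i)})^{-1}\phi^{(i)}$. Modulo the radical we have $g\equiv r=1$, so $g$ is invertible. Since $\phi^{(r)}=\phi'^{(r)}$, we have $Sg\circ\phi=\phi'g$.
\end{proof}

Let $\Sigma$ be the set of additive maps $\sigma\colon k\to k$ such that
$$\sigma(\theta c)=\theta^q\sigma(c)\quad\text{whenever }c\in k\text{ and }\theta^r=1 .$$
The basic example is $\sigma(c)=c^q$. By \eqref{aq}, every $\sigma\in\Sigma$ satisfies $\sigma(\theta^ac)=\theta\sigma(c)$.

Fix $\sigma\in\Sigma$. We define linear forms $t^\sigma_V$, first for indecomposable objects $V$ of $\smod\La$. If $V\not\cong SV$, put $t^\sigma_V=0$. If $V\cong SV$, rescaling and Lemma \ref{norm}(2) give a normalized $\phi_V\colon V\to SV$, and we put
$$t^\sigma_V(c\phi_V+\rho)=c\,\sigma(\chi(\phi_V))\qquad\text{for }c\in k\text{ and }\rho\text{ in the radical}.$$
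Any other normalized morphism is congruent to $\theta\phi_V$ for some $\theta$ with $\theta^r=1$. By Lemma \ref{norm}(3) its character is $\theta^a\chi(\phi_V)$. So $t_V^\sigma$ does not depend on the choice of $\phi_V$, and it is invariant under conjugation.

For $M=\bigoplus V_i$ with $V_i$ indecomposable, put $t^\sigma_M(\phi)=\sum_it^\sigma_{V_i}(\phi_{ii})$. Condition (T1) holds between indecomposable objects: either $f$ and $\phi$ are both invertible, or both sides vanish. By linearity it holds in general. In particular, $t^\sigma_M$ is independent of the decomposition.

\begin{lem}\label{char}
Let $\phi\colon M\to SM$.
\begin{itemize}
\item[(1)] If $\Nm(\phi)$ is nilpotent, then $t^\sigma_M(\phi)=0$.
\item[(2)] If $\phi$ is normalized, then $t^\sigma_M(\phi)=\sigma(\chi(\phi))$.
\end{itemize}
\end{lem}

\begin{proof}
Write $M=\bigoplus_VM_V$, where $M_V$ is a sum of copies of the indecomposable object $V$. Modulo the radical, $\phi$ has only components $M_{SV}\to S(M_V)$. If $V\cong SV$, this component is congruent to $\phi_V\otimes A_V$ for a matrix $A_V$ over $k$, and the corresponding block of $\Nm(\phi)$ is congruent to $A_V^r$. We have
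$$t^\sigma_M(\phi)=\sum_{V\cong SV}\operatorname{trace}(A_V)\,\sigma(\chi(\phi_V)).$$
In case (1) the matrices $A_V$ are nilpotent, so this sum is zero.

In case (2) we have $A_V^r=1$. After a conjugation, $A_V$ is diagonal, and its entries $\theta_{V,i}$ are $r$-th roots of unity. Let $M'$ be the sum of the $M_V$ with $V\not\cong SV$. Let $\phi'\colon M'\to SM'$ consist of the components $M_{SV}\to S(M_V)$ of $\phi$. Then $\Nm(\phi')$ is block diagonal and congruent to $1$. By Lemma \ref{norm}(2), we can normalize $\phi'$ without changing its block form or its class modulo the radical.

The morphism $\zeta_{M'}\phi'^{(a)}$ has only components $M_{S^aV}\to S(M_V)$. None of them is a diagonal block, because $S^rV\cong V$ and $a$ is prime to $r$. Hence $\chi(\phi')=0$. Now $\phi$ is congruent to the normalized morphism $\phi'\oplus\bigoplus_{V,i}\theta_{V,i}\phi_V$. Lemma \ref{norm}(3) gives
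$$\sigma(\chi(\phi))=\sigma\Big(\sum_{V,i}\theta_{V,i}^a\,\chi(\phi_V)\Big)=\sum_{V,i}\theta_{V,i}\,\sigma(\chi(\phi_V))=t^\sigma_M(\phi).\qedhere$$
\end{proof}

\begin{thm}\label{additive}
For each $\sigma\in\Sigma$, the family $t^\sigma$ is an additive trace which vanishes on simple modules.
\end{thm}

\begin{proof}
If $V$ is simple and $V\cong SV\cong\Omega^{-5}V$, then $\Omega V\cong V$, since $\Omega^rV\cong V$ and $r$ is prime to $5$. This is impossible, because indecomposable projective modules have length at least $n$. So $t^\sigma_V=0$.

It remains to prove (T2). Let $\mathcal E$ be the category of short exact sequences of modules, modulo the morphisms which factor through a short exact sequence of projective modules. It is Krull-Schmidt and Hom-finite. A bimodule morphism which factors through a projective bimodule induces the zero morphism on $\mathcal E$. Hence $S$ and $\iota$ act on $\mathcal E$, and parts (1) and (2) of Lemma \ref{norm} hold in $\mathcal E$ with the same proofs. Taking one of the three terms of a sequence is a functor $\mathcal E\to\smod\La$ which is compatible with $S$ and $\iota$.

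Let $\phi\colon\xi\to S\xi$. Decompose $\xi$ in $\mathcal E$ according to the eigenvalues of $\Nm(\phi)$. By Lemma \ref{norm}(1), $\phi$ respects this decomposition. So we may assume that $\Nm(\phi)$ has a single eigenvalue. If it is zero, all three terms of (T2) vanish by Lemma \ref{char}(1).

Otherwise we rescale $\phi$, which is harmless since (T2) is linear, so that $\Nm(\phi)$ is unipotent. Choose $u$ as in Lemma \ref{norm}(2). The norm of $\phi-\phi u$ is $\Nm(\phi)(1-u)^r$, which is nilpotent. By Lemma \ref{char}(1) we may replace $\phi$ by $\phi u$. Now the three components of $\phi$ are normalized, and Lemma \ref{char}(2) gives
$$t^\sigma_M(\phi_M)=\sigma(\chi(\phi_M))=\sigma\big(\chi(\phi_L)+\chi(\phi_N)\big)=t^\sigma_L(\phi_L)+t^\sigma_N(\phi_N).\qedhere$$
\end{proof}

We write $\C_\sigma$ for the triangulated category $(\C,[1],\Delta_{t^\sigma})$ given by Theorem \ref{twist}. To see that it is new, we need a module with non-zero character.

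For $i\in\ZZ/m$ let $X_i=(i,i+3)$, and put $X=\bigoplus_iX_i$. A pair represents a summand of $X$ exactly when the difference of its entries is $3$ or $m-3$. By \eqref{rect}, the morphisms $X_i\to X$ have a basis consisting of the identity $e_i$ and the paths
\begin{align*}
x_i&\colon X_i\to(i+1,i+4)=X_{i+1},\\
w_i&\colon X_i\to(i,i+m-3)=X_{i-3},\\
z_i&\colon X_i\to(i+1,i+m-2)=X_{i-2}.
\end{align*}
Their lengths are $2$, $m-6$ and $m-4$. Put $x=\sum x_i$, $w=\sum w_i$ and $z=\sum z_i$. Since $m\geq9$, we have
\begin{equation}\label{rel}
x^2=w^2=0,\qquad xw=wx=z,
\end{equation}
and these relations already hold in $\ZZ[\Pi]$. In characteristic $2$ the endomorphism
$$d=x+w\in\End_\C(X)$$
satisfies $d^2=0$. Let $U=X/\im d$.

\begin{prop}\label{U}
\begin{itemize}
\item[(1)] We have $\Ker d=\im d$. Hence $U\cong\Omega U\cong SU$ in $\smod\La$.
\item[(2)] We have $\sEnd(U)=k[x]/(x^2)$.
\item[(3)] We have $\chi(\phi_U)\neq0$.
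\end{itemize}
\end{prop}

\begin{proof}
(1) We show that $d$ acts on $\Hom_\C(Y,X)$ with rank half the dimension, for each indecomposable object $Y$. By rotational symmetry we may take $Y=(0,j)$ with $2\leq j\leq(m-1)/2$.

If $j=2$, then \eqref{rect} gives a basis $y,wy$, where $y$ ends at $(0,3)$, and $dy=wy$. If $j\geq3$, there is a basis $y,xy,y',xy'$, where $y$ ends at $(j-3,j)$ and $y'$ ends at $(0,m-3)$. The path $wy'$ ends at $(m-6,m-3)$, which is outside the rectangle, so $wy'=0$. The path $wy$ lies in the span of $y'$ and $xy'$. Thus $dy=xy+wy$ and $dy'=xy'$ are linearly independent.

(2) By (1), the periodic complex $(X,d)$ is a complete resolution of $U$. So both $\sEnd(U)$ and $\Ext^1_\La(U,U)$ are the homology of right multiplication by $d$ on $\Hom_\La(X,U)=B/dB$, where $B=\End_\C(X)$. The space $dB$ is spanned by the elements $x_i+w_i$ and $z_i$. Hence the classes of the $e_i$ and the $x_i$ form a basis of $B/dB$, and in this space
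$$e_id=x_{i-1}+w_{i+3}=x_{i-1}+x_{i+3},\qquad x_id=0 .$$
Since $m$ is odd, $4$ generates $\ZZ/m$. So the cycles are spanned by $1$ and the $x_i$, and the boundaries are the combinations of the $x_i$ whose coefficients add up to zero. Therefore $1$ and $x$ form a basis of the homology, and $x^2=0$.

(3) The class $E_U\in\Ext^1_\La(U,U)$ is represented by $E(d)=2x+(m-6)w=w$. In $B/dB$ we have $w=x$. So $E_U$ is the composite of an isomorphism $\Omega U\to U$ with $x$. By Lemma \ref{bimod}(2) and the naturality of $E$, we get $\zeta_U\phi_U^{(a)}=c\,\phi_Ux$ for some $c\in k^\times$. The space $\sHom(U,SU)$ has the basis $\phi_U,\phi_Ux$, and the non-zero element $x$ pairs to zero with $\phi_Ux$. By Lemma \ref{serre}(2) we have $\tr_U(\phi_Ux)\neq0$.
\end{proof}

Let $\Sigma^*$ be the set of $\sigma\in\Sigma$ with $\sigma(\chi(\phi_U))\neq0$. It contains the map $c\mapsto c^q$.

\begin{cor}\label{nonscalar}
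For $\sigma\in\Sigma^*$, the endomorphism $\eps_U$ attached to $t^\sigma$ is a non-zero multiple of $x$.
\end{cor}

\begin{proof}
It is non-zero because $t^\sigma_U\neq0$, and it is nilpotent by Proposition \ref{lift}.
\end{proof}

\section{Categories without a model}

We first locate the triangle which will detect the twist. Write $d=jp$, where $p\colon X\to U$ is the projection and $j\colon U\to X$ is a monomorphism.

\begin{lem}\label{tri}
There is a triangle $(d,d,ip)\in\Delta$ in which $i\colon U\to X[1]$ is a monomorphism.
\end{lem}

\begin{proof}
Take a triangle $(d,g,h)$ with third object $Z$. Then $g$ induces a monomorphism $U\to Z$. As $d$ is a radical morphism, $\im d=\Ker d$ contains the socle of $X$, so $j$ is an injective hull. We may thus write $Z=X\oplus Z'$ with $g=\binom d0$. Now $h$ embeds the injective module $Z'$ into $\Ker d[1]=\im d[1]$, which lies in the radical of $X[1]$. Hence $Z'=0$.
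\end{proof}

Let $\Delta'$ be any triangulation of $(\C,[1])$ which contains a triangle $(d,d,h')$. The \emph{Toda bracket} $\langle d,d,d\rangle_{\Delta'}$ is the set of morphisms $\beta\colon X[1]\to X$ such that $\beta h'=d\gamma$ for some $\gamma\colon X\to X$ with $\gamma d=d$. It is a coset of $dI_X+I_Xd$, where $I_X=\Hom_\C(X[1],X)$. We have $I_X=eIe$, where $e\in\La$ is the idempotent of the summand $X$ of $G$.

In the presence of a model, Toda brackets are governed by a class in Mac Lane cohomology, which is in general larger than Hochschild cohomology. The next proposition shows that Hochschild cohomology suffices for our particular bracket.

\begin{prop}\label{toda}
If $(\C,[1],\Delta')$ has a model, then there is a $k$-linear Hochschild $3$-cocycle $\mu$ of $\La$ with values in $I$ such that $e\mu(d,d,d)e\in\langle d,d,d\rangle_{\Delta'}$.
\end{prop}

\begin{proof}
Let $R$ be the endomorphism ring spectrum of $G$ in a model, and let $P$ be the $1$-truncation of its connective cover. Then $\pi_0P=\La$ and $\pi_1P=I$. Toda brackets of endomorphisms of $G$ are the Toda brackets of $P$; signs play no role in characteristic $2$. Multiplying a bracket formed on $G$ by $e$ on both sides gives the bracket formed on $X$. So it is enough to find $\mu$ such that $\mu(d,d,d)$ lies in the bracket $\langle d,d,d\rangle$ of $P$.

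{\bf Step 1: the Hopf element $\eta$ is zero in $\pi_1P$.} On the mod $2$ Moore spectrum, twice the identity is the composite of the projection to the top cell, $\eta$, and the inclusion of the bottom cell. Hence, on the cone $C$ of $2\cdot1_G$, the morphism $2\cdot1_C$ is the composite $C\to G[1]\xrightarrow{\eta}G\to C$. We have $2\cdot1_C=0$ and $2\cdot1_G=0$. The second equality makes $C\to G[1]$ a split epimorphism and $G\to C$ a split monomorphism. So $\eta=0$.

{\bf Step 2: comparison with a dg ring.} Let $A=\SP[\Pi]$ be the endomorphism ring spectrum of the sum of all objects in the spectral category $\Sigma^\infty\Pi$. As a spectrum it is a finite sum of copies of the sphere spectrum $\SP$, and $\ZZ\otimes A=\ZZ[\Pi]$. We have ring maps $A\to\ZZ[\Pi]\to\La$.

The map $P\to\La$ is a square-zero extension by $I[1]$, by \cite[Corollary 7.4.1.28]{Lu}. Its pullback $P'=P\times_\La A$ is a square-zero extension of $A$. It is classified by a map of $A$-bimodules $L_A\to I[2]$, where $L_A$ is the fibre of the multiplication $A\otimes A\to A$; see \cite[Theorem 7.3.5.1]{Lu}. The discrete bimodule $I$ is the restriction of an ordinary $\ZZ[\Pi]$-bimodule. By adjunction, the classifying map therefore factors through $\ZZ\otimes L_A$. This is the fibre of the multiplication $\ZZ[\Pi]\otimes_\ZZ\ZZ[\Pi]\to\ZZ[\Pi]$. Thus $P'$ is also the pullback along $A\to\ZZ[\Pi]$ of a $\ZZ$-linear square-zero extension $P''$ of $\ZZ[\Pi]$ by $I[1]$. By \cite{Sh} we may regard $P''$ as a dg ring.

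We have obtained ring maps $P\leftarrow P'\to P''$. There is an exact sequence
$$0\to I\to\pi_1P'\to\pi_1A\to0,$$
and $\pi_1A=\eta\,\pi_0A$. So $\pi_1P'=I+\eta\,\pi_0P'$. The element $\eta$ vanishes in the dg ring $P''$, and it vanishes in $P$ by Step 1. Hence the two maps $\pi_1P'\to\pi_1P=I$ and $\pi_1P'\to\pi_1P''=I$ coincide.

{\bf Step 3: the cocycle.} We may assume that $P''$ lies in non-negative homological degrees. Since $H_0P''=\ZZ[\Pi]$ is a free abelian group, there are an additive section $s\colon\ZZ[\Pi]\to P''_0$ and a biadditive map $\kappa$ to $P''_1$ with $\partial\kappa(u,v)=s(uv)-s(u)s(v)$. The formula
$$\mu(u,v,y)=[\,s(u)\kappa(v,y)-\kappa(uv,y)+\kappa(u,vy)-\kappa(u,v)s(y)\,]\in H_1P''=I$$
defines a Hochschild $3$-cocycle of $\ZZ[\Pi]$. When $uv=vy=0$, its value lies in the Massey product $\langle u,v,y\rangle$. As $\La=k\otimes\ZZ[\Pi]$ and $k$ acts centrally on $I$, the cocycle extends $k$-linearly to $\La$.

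By \eqref{rel}, the elements $d_\pm=x\pm w$ of $\ZZ[\Pi]=\pi_0P'$ satisfy $d_+d_-=d_-d_+=0$. Both map to $d\in\La$. Take an element of the bracket $\langle d_+,d_-,d_+\rangle$ of $P'$. Its image in $\pi_1P''$ is congruent to $\mu(d,d,d)$ modulo $dI+Id$. Its image in $\pi_1P$ lies in $\langle d,d,d\rangle$. The two images are equal by Step 2, and the proposition follows.
\end{proof}

\begin{thm}\label{nomodel}
For every $\sigma\in\Sigma^*$, the triangulated category $\C_\sigma$ has no model.
\end{thm}

\begin{proof}
Let $\alpha$ be an admissible automorphism of $U$. By Lemma \ref{tri} we have $(d,d,ip)\in\Delta$ and $(d,d,i\alpha p)\in\Delta_{t^\sigma}$. The endomorphisms $\gamma$ of $X$ with $\gamma d=d$ are those of the form $1+\psi p$, and for them $d\gamma=j(1+p\psi)p$. Hence elements $\beta\in\langle d,d,d\rangle_\Delta$ and $\beta'\in\langle d,d,d\rangle_{\Delta_{t^\sigma}}$ satisfy
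\begin{equation}\label{br}
\beta i=j(1+p\psi),\qquad\beta'i\alpha=j(1+p\psi')
\end{equation}
for some $\psi,\psi'\colon U\to X$. The morphisms $p\psi$ and $p\psi'$ are stably zero. In particular $\beta\neq0$, since $U$ is not projective.

Suppose that $\C_\sigma$ has a model. The usual triangulation has one as well. Let $\mu$ and $\mu'$ be the cocycles given by Proposition \ref{toda} for $\Delta$ and for $\Delta_{t^\sigma}$. Since $d^2=0$, a coboundary takes a value in $dI+Id$ at $(d,d,d)$. The bracket for $\Delta$ does not contain $0$, so $\mu$ is not a coboundary. By \eqref{period},
$$\HH^3(\La,I)\cong\sHom_{\La^e}(I,I)\cong\sHom_{\La^e}(\La,\La),$$
and this is a quotient of the centre $k$ of $\La$. So $\mu'$ is cohomologous to $c\mu$ for some $c\in k$.

We can therefore take $\beta=e\mu(d,d,d)e$ and $\beta'=c\beta$ in \eqref{br}. As $j$ is a monomorphism, we get $c(1+p\psi)\alpha=1+p\psi'$. In $\sEnd(U)$ this reads $c(1+\eps_U)=1$, which contradicts Corollary \ref{nonscalar}.
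\end{proof}

\section{Applications}

We first check that the twist is invisible to the theory of hearts. Definitions of twin cotorsion pairs and their hearts can be found in \cite[Section 2]{LYZ}.

\begin{prop}\label{same}
For every $\sigma\in\Sigma$, the triangulated categories $\C$ and $\C_\sigma$ have the same cluster tilting objects, the same twin cotorsion pairs, the same hearts with the same almost split sequences, and the same Auslander-Reiten triangles. Both are $2$-Calabi-Yau.
\end{prop}

\begin{proof}
The cluster tilting condition and the bifunctorial isomorphism $\Hom_\C(Y,Z)\cong D\Hom_\C(Z,Y[2])$ involve only the linear category and its shift functor. By the definition of $\Delta_{t^\sigma}$, a sequence $Y'\to Y\to Y''$ begins a triangle of $\C$ if and only if it begins a triangle of $\C_\sigma$. Twin cotorsion pairs and their hearts are defined in terms of such sequences and the groups $\Hom_\C(Y,Z[1])$, so they coincide. The short exact sequences of a heart are all its kernel-cokernel pairs \cite[Section 3]{LYZ}, so the almost split sequences coincide too.

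The connecting morphism of an Auslander-Reiten triangle has simple image. The only admissible automorphism of a simple module is the identity, so these triangles are not changed.
\end{proof}

\begin{thm}\label{KRfails}
Let $\sigma\in\Sigma^*$. Then $\C_\sigma$ is a finite $2$-Calabi-Yau triangulated category. It has a cluster tilting object $T$ with $\End(T)\cong kA_n$, and the heart $\C_\sigma/\add T$ is equivalent to $\modd kA_n$. But $\C_\sigma$ is not triangle equivalent to any cluster category, nor to the stable category of any Frobenius category.
\end{thm}

\begin{proof}
The object $T=\bigoplus_{j=2}^{m-2}(0,j)$ has the stated properties in $\C$. By Proposition \ref{same}, it has them in $\C_\sigma$. Cluster categories and stable categories of Frobenius categories have models, so the last assertion follows from Theorem \ref{nomodel}.
\end{proof}

Finally, we count the new triangulations.

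\begin{thm}\label{many}
The categories $\C_\sigma$ with $\sigma\in\Sigma^*$ fall into $2^{|k|}$ classes under $k$-linear triangle equivalence.
\end{thm}

\begin{proof}
We claim that every element of $k^\times$ is the character of a normalized morphism. For $s\in k^\times$, twist modules by the automorphism of $\La$ which multiplies the part of degree $i$ by $s^i$. Since $K$ is graded, this operation commutes with $S$, and it preserves the forms $\tr_M$. After replacing $s$ by $s^{-1}$ if necessary, the twist $\phi_s$ of $\phi_U$ satisfies
$$\Nm(\phi_s)=s^{\deg\iota},\qquad\chi(\phi_s)=s^{\deg\zeta}\chi(\phi_U).$$
Choose $c$ with $c^rs^{\deg\iota}=1$. Then $c\phi_s$ is normalized, and
$$\chi(c\phi_s)^r=s^{r\deg\zeta-a\deg\iota}\chi(\phi_U)^r .$$
By Lemma \ref{bimod}(3) and Proposition \ref{U}(3), the right-hand side runs through $k^\times$. We may also multiply $c$ by any $r$-th root of unity $\theta$, which multiplies the character by $\theta^a$. Since $a$ is prime to $r$, the claim follows.

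By Lemma \ref{char}(2), the trace $t^\sigma$ now determines $\sigma$. So, by Theorem \ref{twist}, different maps $\sigma$ give different triangulations. Let $F$ be the finite subfield of $k$ generated by the $r$-th roots of unity. The set $\Sigma$ consists of the maps $k\to k$ which are semilinear for the automorphism $c\mapsto c^q$ of $F$. As $\dim_Fk=|k|$, the set $\Sigma^*$ has cardinality $2^{|k|}$.

On the other hand, a $k$-linear autoequivalence of $\C$, together with an isomorphism commuting it with $[1]$, is specified up to isomorphism by finitely many elements of $k$. These data determine the image of a triangulation. Each equivalence class therefore contains at most $|k|$ triangulations, and there are $2^{|k|}$ classes.
\end{proof}

\begin{rem}
The smallest of our examples has $27$ indecomposable objects, the diagonals of a nonagon. It is obtained from the cluster category of type $A_6$ with $\sigma(c)=c^8$. In it, the triangle $X\xrightarrow{d}X\xrightarrow{d}X\xrightarrow{h}X[1]$ of Lemma \ref{tri} is replaced by the triangle with connecting morphism $h(1+cx)$, for a non-zero scalar $c$.
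\end{rem}

\end{document}
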